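# Energy minimization and nonlinear dynamical stability of elastic phase boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study phase boundaries in an arbitrary hyperelastic material, in any dimension, under any smooth monotone kinetic relation, including the Maxwell rule. If the second variation of the energy is coercive, a planar boundary is nonlinearly stable, without loss of derivatives, for a time inversely proportional to the size of the perturbation. The same condition gives local existence for curved boundaries. If the second variation of a static boundary takes a negative value, the problem is ill-posed. We also prove that quasiconvexity, although a non-strict inequality, forces coercivity under a generic condition on the elastic moduli. As applications we prove that all martensitic twins are stable and give an explicit criterion for Hadamard materials.

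## 1. Introduction

Let $d\ge2$, let $W$ be smooth on $\{F\in\mathbb R^{d\times d}:\det F>0\}$, and put $\sigma=DW$. A two-phase motion $y(t,x)$ is smooth on each side of a hypersurface with normal speed $V$ and unit normal $\nu$ pointing into the $+$ side. It solves

$$
\begin{gathered}
y_{tt}=\operatorname{div}\sigma(\nabla y),\\
[y]=0,\qquad V[y_t]+[\sigma]\nu=0,\qquad f:=[W]-\langle\sigma\rangle:[\nabla y]=k(V).
\end{gathered}\tag{1.1}
$$

Here $[\cdot]$ is the jump, $\langle\cdot\rangle$ is the mean, and the kinetic function $k$ is smooth and nondecreasing [AK]. The Maxwell rule is $k\equiv0$.

### 1.1 Previous results

Freistühler and Plaza [FP] derived the Lopatinskiĭ determinant of (1.1). Their route to nonlinear stability is the Majda–Métivier theory (see [C]). It needs constant multiplicity of the wave speeds and the *uniform* Lopatinskiĭ condition.

Plaza [P] evaluated the determinant numerically for one model of a twin. Freistühler, Morales, Plaza and Vallejo [FMPV] evaluated it analytically for a two-parameter family of two-dimensional Hadamard interfaces with $h''(J^\pm)=0$. Under the Maxwell rule the uniform condition fails in that family. For antiplane shear see Fried [Fr]. For isothermal fluids, weakly stable phase boundaries [B] were constructed by Nash–Moser iteration, with loss of derivatives [CS].

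On the variational side, the second variation at an interface was studied by Fu and Freidin [FF] and by Grabovsky, Kucher and Truskinovsky [GKT]. Grabovsky and Truskinovsky [GT1] showed that quasiconvexity and the Maxwell rule imply non-strict energetic stability of the interface. They derived algebraic necessary conditions in [GT2]. Serre [S] related well-posedness to convexity of the energy for linear variational problems on a fixed half-space.

The authors of [FMPV] note that a connection between variational and dynamical stability of phase boundaries has not been established. We establish it for general $W$ and at the nonlinear level. (They announce further work on Lopatinskiĭ conditions and Hadamard materials, which I have not seen. It may overlap with Theorem 3(a) and the criterion in Theorem 5(b).)

### 1.2 Setting

A *planar front* is a solution $\bar y^\pm=F^\pm x+v^\pm t$ on $\pm(x_d-ct)>0$, with $[F]=a\otimes e_d$ and $a\ne0$. It is *static* if $c=0$ and $v^\pm=0$. Define the symmetric acoustic tensors by $r\cdot N^\pm(\zeta)r=D^2W(F^\pm)(r\otimes\zeta,r\otimes\zeta)$. We always assume

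$$N^\pm(\zeta)>c^2\zeta_d^2\,\mathrm{Id}\qquad(\zeta\in\mathbb R^d\setminus0).\tag{H}$$

For static fronts this is strong ellipticity of the two phases.

For $\omega=(\omega^+,\omega^-)\in\mathbb R^{2d}$ put

$$\ell(\omega)=-\frac{a\cdot(\omega^+-\omega^-)}{|a|^2},\qquad S=\{\omega:\ \omega^+-\omega^-\in\mathbb Ra\}.$$

Let $u^\pm\in H^1(\{\pm x_d>0\})$ have traces in $S$, so that $[u]=-a\psi$ with $\psi=\ell(u^+,u^-)$. The *second variation* is

$$
Q(u)=\sum_\pm\int_{\pm x_d>0}\Big(D^2W(F^\pm)(\nabla u^\pm,\nabla u^\pm)-c^2|\partial_du^\pm|^2\Big)+2\int_{x_d=0}\langle u\rangle\cdot[\sigma]\nabla'\psi .
$$

Here $\nabla'$ is the tangential gradient, and the last integral is an $H^{1/2}$–$H^{-1/2}$ pairing. The front is *coercive* if $Q(u)\ge c_*\|\nabla u\|_{L^2}^2$ for some $c_*>0$. By Lemma 2.2 this means that a Hermitian matrix $M(\xi)$ of size $d+1$ is positive definite for every tangential wave vector $\xi\neq0$.

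Let $\Omega=\{z_d>0\}\subset\mathbb R^d$ and $\Gamma=\partial\Omega$. We encode a motion near the planar front by a single function $U=(u^+,u^-)$ on $\Omega$:

$$u^\pm(t,z',z_d)=(y-\bar y^\pm)(t,\,z',\,ct\pm z_d+\psi),\qquad \psi=\ell(U).\tag{1.2}$$

Section 2 shows that this is an invertible change of unknowns. The interface is $x_d=ct+\psi|_\Gamma$.

We write $\partial$ for the space-time gradient and $H^\infty=\bigcap_rH^r$. A function is *flat* if it vanishes to infinite order at $t=0$. Initial data are *compatible* if they are the data of a continuous two-phase motion that solves (1.1) up to flat errors. This is necessary for a smooth solution. It holds, for example, for any small perturbation of a planar front that vanishes near the interface.

### 1.3 Results

**Theorem 1 (nonlinear stability).** *Let a planar front, static or moving, be coercive. Fix an integer $s>d/2+1$. There are $\delta_0,\tau_0,C>0$ such that, for all compatible data $(U,U_t)|_{t=0}=(U_0,U_1)\in H^\infty$ with*

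$$\|\nabla U_0\|_{H^s}+\|U_1\|_{H^s}\le\delta\le\delta_0,$$

*problem (1.1) has a unique solution $U\in H^\infty([0,\tau_0/\delta]\times\Omega)$, and*

$$\sup_{0\le t\le\tau_0/\delta}\|\partial U(t)\|_{H^s}\le C\delta .$$

*Two such solutions satisfy $\|\partial(U-\tilde U)(t)\|_{L^2}\le C\|\partial(U-\tilde U)(0)\|_{L^2}$. The constants depend on $k$ only through upper bounds for finitely many derivatives.*

Thus the estimates are uniform as the dissipation vanishes. Neither constant multiplicity nor the uniform Lopatinskiĭ condition is assumed.

**Theorem 2 (curved fronts, large data).** *Consider compatible piecewise smooth data, with $\nabla y$ and $y_t$ periodic in $x$ and a smooth closed interface in the torus. Suppose that $W$ is strongly elliptic at all values of the initial gradient, and that the planar front obtained by freezing the data at any interface point is coercive. Then (1.1) has a piecewise smooth solution for a short time. Any two such solutions agree near $t=0$.*

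**Theorem 3 (converse).** *Consider a static planar front.*

*(a) For each $\xi\neq0$, the number of independent growing normal modes equals the number of negative eigenvalues of $M(\xi)$, and their growth rates are real. Hence, for every $k$, the weak Lopatinskiĭ condition holds if and only if $Q\ge0$.*

*(b) Suppose $Q$ takes a negative value. Fix $T>0$, $\vartheta>1/2$ and integers $l\ge s>d/2+1$. There are compatible data $(0,U_1^n)$, with $U_1^n\in C_c^\infty(\Omega)$ and $\delta_n=\|U_1^n\|_{H^l}\to0$, for which no $H^\infty$ solution on $[0,T]$ satisfies $\sup_t\|\partial U\|_{H^s}\le\delta_n^\vartheta$.*

**Theorem 4 (quasiconvexity forces coercivity).** *Let a static planar front satisfy $f=0$, and let $W$ be quasiconvex at $F^-$. Then $Q\ge0$. Suppose also:*

(G) *For each $\xi\in\mathbb R^{d-1}\setminus0$, at least one of the two polynomials $p\mapsto\det N^\pm(\xi+pe_d)$ has only simple roots.*

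*Then the front is coercive. It is therefore nonlinearly stable for every $k$ with $k(0)=0$.*

Quasiconvexity and $f=0$ are classical necessary conditions at the interface of a strong local minimizer [GT1]. For $d=2,3$, condition (G) holds for an open dense set of pairs $D^2W(F^\pm)$. It cannot simply be omitted. Both facts are proved in Section 6.

**Theorem 5 (applications).**

*(a) Twins. Suppose $[F]=a\otimes e_d\neq0$, $[W]=0$, $\sigma(F^\pm)=0$, and $D^2W(F^\pm)(H,H)\ge c_1|\operatorname{sym}(H(F^\pm)^{-1})|^2$ with $c_1>0$. Then the static front is coercive.*

*(b) Hadamard materials. Let $W=\frac\mu2|F|^2+h(\det F)$ with $h$ arbitrary. Consider a planar front with $F^\pm=\operatorname{diag}(B,m_\pm)$, where $B$ has size $d-1$ and $m_\pm>0$. Put $J^\pm=\det F^\pm$, $\theta=(\det B)^2$ and*

$$
\varkappa_\pm=m_\pm\sqrt{1-\tfrac{c^2}\mu}\,\frac{|B^{-T}\xi|}{|\xi|},\qquad
g_\pm=\frac{\theta h''(J^\pm)}{\mu-c^2},\qquad
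\hat g_\pm=\frac{g_\pm}{1+\sqrt{(1+g_\pm)(1+g_\pm\varkappa_\pm^2)}} .
$$

*The lowest eigenvalue of $M(\xi)$ has the sign of*

$$\mathcal D(\xi)=\sum_\pm\Big(1-\varkappa_\mp^2+\frac{\hat g_\pm}{1+\hat g_\pm}(\varkappa_+-\varkappa_-)^2\Big).$$

*Every strongly elliptic static interface on the jump set that satisfies the generalized Legendre–Hadamard conditions of [GT2] is coercive.*

The converse is proved only for static fronts. The nonlinear problem in the borderline case, where $Q\ge0$ is not coercive, is not decided here.

## 2. Reduction to a fixed half-space

Formula (1.2) is a dynamic version of the hodograph and reflection method of [KNS]. It removes the free boundary and keeps the Lagrangian structure.

Use the coordinates $(z_0,\dots,z_d)=(t,x',x_d-ct)$. Greek indices run over $0,\dots,d$ and Latin indices over $1,\dots,d$. For $P=\partial y$ put

$$\mathcal W(P)=W(P_1,\dots,P_d)-\tfrac12|P_0-cP_d|^2,\qquad\mathcal T=D\mathcal W .$$

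Let the interface be $z_d=\varphi$, with conormal $n=(-\partial_0\varphi,\dots,-\partial_{d-1}\varphi,1)$. The quadratic kinetic term contributes nothing to $[\mathcal W]-\langle\mathcal T\rangle:[P]$, so this quantity equals $f$. Thus (1.1) reads

$$\operatorname{Div}\mathcal T=0,\qquad[y]=0,\qquad[\mathcal T]n=0,\qquad f=k(V).$$

Suppose the gradients of $y-\bar y^\pm$ and of $\varphi$ are uniformly small. Extend $y-\bar y^\pm$ across the interface with small Lipschitz constant. Then (1.2) determines $\psi$ by the contraction principle, and $\psi$ has small Lipschitz constant. Continuity of $y$ gives $\psi|_\Gamma=\varphi$. Hence

$$\Theta^\pm(z)=(z_0,\dots,z_{d-1},\pm z_d+\psi)$$

maps $\{z_d>0\}$ onto the $\pm$ phase, and $U$ is smooth by the implicit function theorem. Conversely, any $U$ with $\partial U$ small and $U|_\Gamma\in S$ defines a continuous two-phase motion.

Let $\bar P^\pm=\partial\bar y^\pm$ and $H^\pm=\partial u^\pm(D\Theta^\pm)^{-1}$. The action density becomes

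$$L(\partial U)=\sum_\pm(1\pm\partial_d\psi)\,\mathcal W(\bar P^\pm+H^\pm).$$

It depends on $\partial U$ alone, because $\psi=\ell(U)$. So does $V=(c+\partial_t\psi)(1+|\nabla'\psi|^2)^{-1/2}$.

A *flux* is a collection $\mathcal F=(\mathcal F^0,\dots,\mathcal F^d;\mathcal F^\Gamma)$ of functions on $[0,T]\times\Omega$, with $\mathcal F^\alpha\in\mathbb R^{2d}$ and $\mathcal F^\Gamma\in\mathbb R$. Its *residual* consists of $\partial_\alpha\mathcal F^\alpha$ in $\Omega$ and of the linear form $S\ni\omega\mapsto\mathcal F^d\cdot\omega-\mathcal F^\Gamma\ell(\omega)$ on $\Gamma$. The flux is *balanced* if its residual vanishes. Equivalently, at each time,

$$\int_\Omega\partial_t\mathcal F^0\cdot w=\int_\Omega\mathcal F^i\cdot\partial_iw+\int_\Gamma\mathcal F^\Gamma\ell(w)\qquad\text{for all }w\in H^1\text{ with }w|_\Gamma\in S.\tag{2.1}$$

Derivatives of a balanced flux in $t$ or $z'$ are balanced. Define

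$$\Phi(\partial U)=\big(DL(\partial U)-DL(0);\ k(V)-k(c)\big).$$

**Lemma 2.1.** *For small $\partial U$, problem (1.1) is equivalent to the conditions that $U|_\Gamma\in S$ and $\Phi(\partial U)$ is balanced. The Hessian $A_0=D^2L(0)$ satisfies*

$$A_0^{00}=-\mathrm{Id},\qquad A_0^{dd}>0,\qquad\int_\Omega A_0^{ij}\partial_ju\cdot\partial_iu=Q(u)\quad\text{if }u|_\Gamma\in S,\tag{2.2}$$

*where $u^-$ is reflected to the lower half-space in $Q$.*

*Proof.* Vary $U$ by $w$, compactly supported in time, with $w|_\Gamma\in S$. The interface varies by $\ell(w)$. The motion varies by $\dot y$, where $\dot y^\pm\circ\Theta^\pm=w^\pm-H_d^\pm\ell(w)$. On the interface, $[\dot y]=-[P_d]\ell(w)$ and $[P]=[P_d]\otimes n$. The transport and divergence theorems give

$$\iint DL(\partial U):\partial w=-\sum_\pm\iint\operatorname{Div}\mathcal T\cdot\dot y^\pm-\iint_\Gamma\big([\mathcal T]n\cdot\langle\dot y\rangle+f\,\ell(w)\big).$$

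The map $w\mapsto(\dot y^+,\dot y^-)$ is invertible on $\mathbb R^{2d}$, and $w\mapsto(\langle\dot y\rangle,\ell(w))$ is a bijection from $S$ to $\mathbb R^{d+1}$. So (1.1) holds exactly when $(DL(\partial U);k(V))$ is balanced. We may subtract the value of this flux at the solution $U=0$.

With $\bar{\mathcal T}_\pm=\mathcal T(\bar P^\pm)$ and $\partial^\pm=(\partial_0,\dots,\partial_{d-1},\pm\partial_d)$, the quadratic part of $L$ is

$$\sum_\pm\Big(\tfrac12D^2\mathcal W(\bar P^\pm)(\partial^\pm u^\pm,\partial^\pm u^\pm)\pm\sum_{\alpha<d}\bar{\mathcal T}_\pm^\alpha\cdot(\partial_d\psi\,\partial_\alpha u^\pm-\partial_\alpha\psi\,\partial_du^\pm)\Big).\tag{2.3}$$

This gives $A_0^{00}=-\mathrm{Id}$ and $A_0^{dd}=\operatorname{diag}(N^\pm(e_d)-c^2)$. For $1\le j<d$, the terms with $\alpha=j$ integrate over $\Omega$ to

$$-\int_\Gamma\psi\,[\sigma e_j\cdot\partial_ju]=\int_\Gamma\partial_j\psi\,[\sigma]e_j\cdot\langle u\rangle,$$

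since $[u]=-a\psi$ and $\int_\Gamma\psi\,\partial_j\psi=0$. ∎

Differentiating $k(V)$ shows that, for small $q$, the linear map $\mathbf A=D\Phi(q)$ has the form

$$\mathbf A\partial u=\big(A^{\alpha\beta}\partial_\beta u;\ \kappa\,\ell(Zu)\big),\qquad Z=\partial_t+b\cdot\nabla',\quad A^{\alpha\beta}=(A^{\beta\alpha})^T,\quad\kappa\ge0.\tag{2.4}$$

Here $A$, $b$, $\kappa$ are smooth in $q$, with $A(0)=A_0$ and $b(0)=0$.

### The matrix $M$

Fourier transformation in $x'$ gives $Q(u)=\int Q_\xi(\hat u)\,d\xi$. For $w^\pm\in H^1(\mathbb R_\pm;\mathbb C^d)$ with $w(0)\in S_{\mathbb C}$,

$$Q_\xi(w)=\sum_\pm\int_{\mathbb R_\pm}e^\pm(w)\,dx_d+I(w(0)),$$

where, with $H=iw\otimes\xi+w'\otimes e_d$,

$$e^\pm(w)=D^2W(F^\pm)(H,\bar H)-c^2|w'|^2,\qquad I(\omega)=2\operatorname{Re}\big(i\,\ell(\omega)\,[\sigma]\xi\cdot\overline{\langle\omega\rangle}\big).$$

Let $\varepsilon=k'(c)$, $\lambda\ge0$ and $\xi\ne0$. By (H) and Plancherel's theorem, the form

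$$Q_\xi(w)+\lambda^2\|w\|_{L^2}^2+\varepsilon\lambda|\ell(w(0))|^2\tag{2.5}$$

is $H^1$-coercive on $\{w(0)=0\}$. For each trace $\omega\in S_{\mathbb C}$ it therefore has a unique minimizer, the decaying solution of its Euler–Lagrange equation. Write the minimum as $\omega^*M(\lambda,\xi)\omega$, and set $M(\xi)=M(0,\xi)$.

**Lemma 2.2.** *The matrix $M(\lambda,\xi)$ is continuous, homogeneous of degree one, strictly increasing in $\lambda$, and positive for large $\lambda$. The form $Q$ is nonnegative if and only if all $M(\xi)\ge0$. It is coercive if and only if all $M(\xi)>0$.*

*Proof.* Continuity follows from the Lax–Milgram lemma, homogeneity from scaling, and monotonicity from (2.5). Since $N^\pm(e_d)>c^2$, we have $Q_\xi(w)\ge c_1\|w'\|^2-C_\xi\|w\|^2$. This gives positivity for large $\lambda$.

Write $w=w_0+w_1$, where $w_1$ is the minimizer with trace $w(0)$. Then $Q_\xi(w)=Q_\xi(w_0)+w(0)^*M(\xi)w(0)$. Compactness of the unit sphere, scaling and Plancherel's theorem give the last two statements. ∎

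## 3. The linear problem

In Sections 3 and 4 the front is coercive. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and $|u|_r=\sum_{|\gamma|\le r}\|\partial^\gamma u(t)\|$, time derivatives included.

**Lemma 3.1.** *There are $\eta,C>0$ with the following property. Let $\mathbf A$ have the form (2.4), with $|A-A_0|+|b|\le\eta$ and $|\partial A|+|\partial b|\le\rho$. Let $u,G\in H^\infty$, with $u|_\Gamma\in S$ and $\mathcal F=\mathbf A\partial u+G$ balanced. Then*

$$\|\partial u(t)\|\le Ce^{C\rho t}\Big(\|\partial u(0)\|+\sup_{[0,t]}\|G\|+(1+\rho)\int_0^t|G|_1\Big).$$

*Proof.* Since $Z$ is tangential, we may take $w=Zu$ in (2.1):

$$\frac d{dt}\int_\Omega\mathcal F^0\cdot Zu=\int_\Omega\mathcal F^\alpha\cdot\partial_\alpha Zu+\int_\Gamma\kappa\,\ell(Zu)^2-\int_\Omega\partial_d\big(G^\Gamma\ell(Zu)\big).$$

Commute $Z$ with $\partial$, and use the symmetry of $A$ and the identity $\int Zh=\frac d{dt}\int h-\int h\operatorname{div}b$. The quantity

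$$E=\int_\Omega\Big(\tfrac12A^{\alpha\beta}\partial_\beta u\cdot\partial_\alpha u+G^\alpha\cdot\partial_\alpha u-G^\Gamma\ell(\partial_du)-\mathcal F^0\cdot Zu\Big)$$

then satisfies

$$E'+\int_\Gamma\kappa\,\ell(Zu)^2\le C\rho\|\partial u\|^2+C\big(\|ZG\|+\|\partial_dG^\Gamma\|+\rho\|G\|\big)\|\partial u\|.\tag{3.1}$$

By (2.2), $E=\frac12\|u_t\|^2+\frac12Q(u)+O(\eta\|\partial u\|^2+\|G\|\|\partial u\|)$. Coercivity and Gronwall's inequality finish the proof. ∎

**Lemma 3.2.** *Let $\mathbf A$ be as in Lemma 3.1, with bounded derivatives of all orders and with $|A-A_0|+|b|+\rho T$ sufficiently small. Let $G\in H^\infty([0,T]\times\Omega)$ have flat residual. Then there is a unique flat $u\in H^\infty$ such that $u|_\Gamma\in S$ and $\mathbf A\partial u+G$ is balanced.*

*Proof.* Uniqueness follows from Lemma 3.1. For existence, change variables by the flow of $Z$. This preserves $t$ and $z_d$, and its differential is close to the identity. It preserves the form (2.4) and reduces us to $b=0$.

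Apply Galerkin's method to (2.1), with zero initial data and a smooth basis of $\{w\in H^1:w|_\Gamma\in S\}$. The approximations $u_N$ solve linear second-order ODEs with positive mass matrix and flat forcing, so they are flat.

Differentiate these equations $n$ times in $t$ and test with $\partial_t^{n+1}u_N$. This gives (3.1) for $\partial_t^nu_N$, with source $G_n=\partial_t^nG+[\partial_t^n,\mathbf A]\partial u_N$. Because $b=0$,

$$\|G_n\|\le C_n\Big(1+\sum_{i<n}\|\partial\partial_t^iu_N\|\Big),\qquad
\|\partial_tG_n\|+\|\partial_dG_n^\Gamma\|\le C_n\Big(1+\sum_{i\le n}\|\partial\partial_t^iu_N\|\Big).$$

Induction on $n$ gives bounds independent of $N$. A limit is a flat solution $u\in C^\infty([0,T];H^1)$.

Suppose all $\partial_t^iu$ are bounded in $H^r$, and those with $i<n$ are bounded in $H^{r+1}$. At each time, $\partial_t^nu$ then solves a coercive elliptic problem with interior data in $H^{r-1}$ and conormal data in $H^{r-1/2}(\Gamma)$. Tangential difference quotients and the invertibility of $A^{dd}$ bound it in $H^{r+1}$. Double induction gives $u\in H^\infty$. ∎

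## 4. Proofs of Theorems 1 and 2

As in the theory of nonlinear Neumann problems [SK, K], we avoid a loss of derivatives by iterating on the time-differentiated equation.

### 4.1 The iteration map

By compatibility and Borel's lemma, there is $U^a\in H^\infty$ with the given data such that $U^a|_\Gamma\in S$ and $\Phi(\partial U^a)$ has flat residual.

Let $q\in H^\infty([0,T]\times\Omega)$ be such that $q-\partial U^a$ is flat and

$$\|q(t)\|\le R(1+t),\qquad|\partial q(t)|_{s-1}\le R,\tag{4.1}$$

where $R+RT$ is small. By Sobolev's inequality, $\mathbf A=D\Phi(q)$ satisfies the hypotheses of Section 3 with $\rho\le CR$.

The flux $\mathbf A\partial\partial_tU^a$ has flat residual. Lemma 3.2 gives a unique $v\in H^\infty$ such that $v|_\Gamma\in S$, $v-\partial_tU^a$ is flat, and $\mathbf A\partial v$ is balanced. Put

$$U=U_0+\int_0^tv,\qquad p=\partial U,\qquad\mathcal F=\Phi(p(0))+\int_0^t\mathbf A\,\partial_tp .$$

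The residual of $\mathcal F$ is constant in time and vanishes at $t=0$, so $\mathcal F$ is balanced. If $p=q$, then $\mathcal F=\Phi(\partial U)$ and $U$ solves (1.1).

Integration by parts in time gives

$$\partial_\alpha\mathcal F=\mathbf A\,\partial_\alpha p+\int_0^t\big(\partial_\alpha\mathbf A\,\partial_tp-\partial_t\mathbf A\,\partial_\alpha p\big).\tag{4.2}$$

The integral contains only first derivatives of $q$ and $p$. This is why the iteration loses no derivative.

**Lemma 4.1.** *Let $r\ge s-1$ and $r'=\max(s-1,r-1)$. Then $|\partial p(t)|_r\le C\mathcal E$, where*

$$\mathcal E=|\partial p(0)|_r+\sup_{[0,t]}|\partial q|_{r'}|\partial p|_{r'}+\int_0^t\big(|\partial q|_r|\partial p|_{r'}+|\partial q|_{r'}|\partial p|_r\big).$$

*The constant depends only on $r$ and on a bound for $|\partial q|_{r'}$.*

*Proof.* We use the Sobolev product rule

$$\|\partial^{\gamma_1}h_1\,\partial^{\gamma_2}h_2\|\le C|h_1|_{r_1}|h_2|_{r_2}\quad\text{if }|\gamma_i|\le r_i\text{ and }r_1+r_2-|\gamma_1|-|\gamma_2|>d/2 .$$

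Since $r'>d/2$, it gives $|\partial\mathbf A|_r\le C|\partial q|_r$. For $|\gamma|\le r$ it also gives

$$\|[\partial^\gamma,\mathbf A]\partial p\|\le C|\partial q|_{r'}|\partial p|_{r'},\qquad
|[\partial^\gamma,\mathbf A]\partial p|_1\le C\big(|\partial q|_r|\partial p|_{r'}+|\partial q|_{r'}|\partial p|_r\big).$$

The same product rule, applied to (4.2), yields

$$\|\partial^\gamma\partial_\alpha\mathcal F-\mathbf A\,\partial\partial^\gamma\partial_\alpha U\|\le C\mathcal E\qquad(|\gamma|\le r).\tag{4.3}$$

*Step 1: hyperbolic estimate.* Let $\partial^\gamma$ involve only $t$ and $z'$. Lemma 3.1, applied to $\partial^\gamma v$ with $G=[\partial^\gamma,\mathbf A]\partial v$, gives $\|\partial\partial^\gamma\partial_tU\|\le C\mathcal E$.

*Step 2: elliptic estimate.* Let $\partial^\gamma$ involve only $z'$. Put $\mathcal G=\partial^\gamma\mathcal F$ and $u_j=\partial^\gamma\partial_jU$ for $1\le j<d$. Apply (2.1) to $\partial_j\mathcal G$ with $w=u_j$. Integrating by parts, with no sum over $j$,

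$$\int_\Omega\partial_j\mathcal G^i\cdot\partial_iu_j=-\int_\Omega\partial_t\mathcal G^0\cdot\partial_ju_j+\int_\Omega\big(\partial_j\mathcal G^\Gamma\,\ell(\partial_du_j)-\partial_d\mathcal G^\Gamma\,\ell(\partial_ju_j)\big).$$

By (4.3) and Step 1, the left side is at least $(c_*-C\eta)\|\nabla u_j\|^2-C\mathcal E\|\nabla u_j\|$. Likewise $\|\partial_t\mathcal G^0\|\le C\mathcal E$. Since $|b|\le\eta$, we also have $\|\nabla\mathcal G^\Gamma\|\le C\mathcal E+C\eta\sum_{i<d}\|\nabla u_i\|$. The constants multiplying $\eta$ do not depend on $r$. For small $\eta$, summing over $j$ gives $\|\nabla u_j\|\le C\mathcal E$.

*Step 3: normal derivatives.* Steps 1 and 2 control all derivatives of $U$ of orders $2,\dots,r+2$ that contain at most one $\partial_d$. From $\partial_\alpha\mathcal F^\alpha=0$ and (4.3),

$$\|A^{\alpha\beta}\partial_\alpha\partial_\beta\partial^\gamma U\|\le C\mathcal E\qquad(|\gamma|\le r).$$

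Since $A^{dd}$ is invertible, induction on the number of normal derivatives controls the rest. ∎

### 4.2 Proof of Theorem 1

The interior equation expresses $\partial_tp$ as a linear function of $\nabla p$ with coefficients smooth in $p$. Hence the functions $p_j=\partial_t^j\partial U^a(0)$ satisfy $\|p_j\|_{H^{s-j}}\le C\delta$ for $j\le s$.

Extend the $p_j$ to $\mathbb R^d$ by an operator bounded on every $H^r$. Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and set

$$q^0=\sum_{j\ge0}\frac{t^j}{j!}\,\chi\big(\lambda_jt\sqrt{1-\Delta}\big)p_j .$$

Choose $\lambda_j=1$ for $j\le s$, and let the other $\lambda_j$ increase rapidly. Then $q^0\in H^\infty$, the difference $q^0-\partial U^a$ is flat, and $|q^0(t)|_s\le C\delta$ for all $t$.

For any $q$ as in (4.1), Lemma 4.1 with $r=s-1$ gives

$$\sup|\partial p|_{s-1}\le C\delta+C(R+RT)\sup|\partial p|_{s-1}.$$

Take $R=C_1\delta$ with $C_1$ large. Then take $T=\tau_0/\delta$ with $\tau_0$ and $\delta_0$ small. With these choices, both $p$ and $q^0$ satisfy (4.1).

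We now choose bounds at the levels $r\ge s$ inductively. Given the bounds at level $r-1$, Lemma 4.1 reads

$$|\partial p(t)|_r\le C_r+C_r\int_0^t\big(|\partial q|_r+|\partial p|_r\big).$$

By Gronwall's inequality, the bound $|\partial q(t)|_r\le R_re^{2C_rt}$ passes from $q$ to $p$ whenever $R_r\ge C_r$. Take $R_r$ so large that $q^0$ satisfies it too.

Let $\mathcal K$ be the set of $q$ that satisfy all these bounds and have $q-\partial U^a$ flat. It is nonempty and convex. It is compact in the topology of locally uniform convergence of all derivatives. The map $q\mapsto p$ sends $\mathcal K$ into itself. Its graph is closed, by uniqueness in Lemma 3.2, so it is continuous. The Schauder–Tychonoff theorem gives a fixed point, and hence a solution.

For two solutions with small gradients, write $\Phi(\partial U)-\Phi(\partial\tilde U)=\bar{\mathbf A}\,\partial(U-\tilde U)$. The map $\bar{\mathbf A}$ can be taken of the form (2.4). Its interior part is an averaged Hessian of $L$. For the boundary part, write $k(V)-k(\tilde V)=\bar k\,(V-\tilde V)$ with $\bar k\ge0$, and apply the mean value formula to $V-\tilde V$.

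Lemma 3.1 now gives the $L^2$ difference estimate, since $\rho T\le C$. With a continuity argument it gives uniqueness. Taking $\tilde U=0$ gives $\|\partial U\|\le C\delta$. Together with (4.1), this is the stated $H^s$ bound. ∎

### 4.3 Proof of Theorem 2

*Local existence.* Take a point of the initial interface as origin, with $\nu=e_d$ there. Encode the approximate motion, relative to the frozen planar front, by a function $U^a$. Then $U^a=O(|z|^2)$ near the origin.

Choose spatial cut-offs $\chi_1,\chi$, with $\chi_1=1$ near $0$ and $\chi=1$ near the support of $\chi_1$. The function $U_\epsilon^a=\chi\,U^a(\epsilon z)/\epsilon$ is $O(\epsilon)$ in every $H^r([0,1]\times\Omega)$.

Choose a flux $G=O(\epsilon)$ whose residual is $-(1-\chi_1)$ times that of $\Phi(\partial U_\epsilon^a)$. To do so, first choose $G^d$ to produce the boundary residual, and then $G^0$ to produce the interior one. Now $\Phi(\partial U_\epsilon^a)+G$ has flat residual.

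Repeat Sections 4.1 and 4.2 with $T=1$, adding $\partial_tG$ to $\mathbf A\partial v$ and $G$ to $\mathcal F$. This only adds $O(\epsilon)$ to $\mathcal E$. For small $\epsilon$ we obtain $U$ with $\Phi(\partial U)+G$ balanced. Scaling back gives a solution of (1.1) near the origin.

*Local uniqueness.* The difference $u$ of two local solutions is flat, by the interior equation. Extend it by zero to $t<0$. It satisfies a homogeneous equation of the form (2.4).

Use the new time $t'=t+z_1^2+\dots+z_d^2$. For small $t'$, the function $u$ has small compact spatial support. On that support the transformed coefficients satisfy the hypotheses of Lemma 3.1. Hence $u=0$ near the origin.

Away from the interface both arguments apply with $\Omega=\mathbb R^d$, where coercivity follows from strong ellipticity. Cover the torus by finitely many compact patches, each inside the domain of a local solution. By local uniqueness and compactness, these solutions agree on the overlaps for a short time. ∎

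## 5. Proof of Theorem 3

**(a)** For a static front $A_0^{0j}=0$. A normal mode $e^{\lambda t+i\xi\cdot z'}w(z_d)$ of the linearized problem is therefore a solution of

$$\lambda^2(w,\phi)+\varepsilon\lambda\,\ell(w(0))\overline{\ell(\phi(0))}+Q_\xi(w,\phi)=0\quad\text{for all admissible }\phi.\tag{5.1}$$

Taking $\phi=w$ and imaginary parts gives

$$\operatorname{Im}\lambda\,\big(2\operatorname{Re}\lambda\,\|w\|^2+\varepsilon|\ell(w(0))|^2\big)=0.$$

So $\lambda$ is real if $\operatorname{Re}\lambda>0$. For $\xi=0$ there is no growing mode, since $Q_0\ge0$.

For $\xi\ne0$ and $\lambda>0$, solutions of (5.1) correspond bijectively to $\ker M(\lambda,\xi)$. By Lemma 2.2, each ordered eigenvalue of $M(\lambda,\xi)$ increases strictly with $\lambda$ and is eventually positive. It has exactly one positive zero if it is negative at $\lambda=0$, and none otherwise.

**(b)** On an open cone of wave vectors, the lowest eigenvalue vanishes at some $\lambda(\xi)>0$. This function is continuous and homogeneous of degree one. Choose $\xi_0$ in the cone where $\dim\ker M(\lambda(\xi),\xi)$ is minimal, and hence locally constant. On a conic neighbourhood of $\xi_0$ we can then choose nonzero modes $w_\xi$, continuous in $\xi$, with $w_{n\xi}(z_d)=w_\xi(nz_d)$. They satisfy $|w_\xi|\le C$ and $|w_\xi'|\le C|\xi|$.

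Choose $\phi\in C_c^\infty((0,\infty);\mathbb C^{2d})$ with $(\phi,w_{\xi_0})\ne0$, and a real $\chi\in C_c^\infty(\mathbb R^{d-1})$ with nonzero integral. Set

$$U_1^n=n^{-K}\operatorname{Re}\big(e^{in\xi_0\cdot z'}\chi(z')\phi(nz_d)\big).$$

These data are compatible, and $\delta_n\le Cn^{l-K}$. Suppose a solution has $\mathcal N=\sup_t\|\partial U\|_{H^s}\le\delta_n^\vartheta$.

The remainder $\Phi(\partial U)-D\Phi(0)\partial U$ is quadratic. It is $O(\mathcal N^2)$ in $L^1(\Omega)$ and $L^1(\Gamma)$, and its time derivative is $O(\mathcal N^2)$ in $L^1(\Omega)$. Put

$$m(t,\xi)=(\hat U_t+\lambda\hat U,w_\xi)+\varepsilon\,\ell(\hat U)\overline{\ell(w_\xi)}\big|_{z_d=0}.$$

By (2.1) and (5.1), $\partial_tm=\lambda m+O(|\xi|\mathcal N^2)$ for almost every large $\xi$ in the conic neighbourhood. Therefore

$$|m(0,\xi)|\le e^{-\lambda T}|m(T,\xi)|+C\mathcal N^2 .$$

Take $L^2$ norms over $|\xi-n\xi_0|\le1$. For large $n$, the left side is at least $c_1n^{-K-1}$, and the norm of $m(T,\cdot)$ is at most $Cn$. Thus

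$$c_1n^{-K-1}\le Cne^{-c_2nT}+Cn^{2\vartheta(l-K)}.$$

Choose $K$ with $2\vartheta(K-l)>K+1$. The inequality then fails for all large $n$. ∎

## 6. Proof of Theorem 4

Suppose a single interface has a mode of zero energy. A wide slab of one phase inside the other then carries two such modes, one on each face. We show that their interaction is larger than the cost of truncating them. Some combination of the two therefore has negative energy, which quasiconvexity forbids.

### Step 1: finite laminates have nonnegative second variation

This step is in the spirit of [GT1]. Put $E(H)=W(F^-+H)-W(F^-)-\sigma(F^-):H$. The relations $f=0$ and $[\sigma]e_d=0$ give $E(a\otimes e_d)=0$.

Let $\phi$ be Lipschitz, periodic in $x'$, and constant on each side of some strip $|x_d|\le R$. Suppose $\nabla\phi$ stays near the segment $[0,a\otimes e_d]$. The function $E$ is defined there, because the determinant is affine on $[F^-,F^+]$. Let $\bar E(\tau)$ be the mean over $x'$ of $\int E(\tau\nabla\phi)\,dx_d$.

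For $\chi\in C_c^\infty(\mathbb R^d;[0,1])$, quasiconvexity gives

$$0\le n^{1-d}\int E\big(\nabla(\chi(x/n)\phi)\big)\,dx\ \longrightarrow\ \int\bar E(\chi(x',0))\,dx'.$$

The region outside the strip contributes $O(1/n)$, since $E(H)=O(|H|^2)$. Letting $\chi(\cdot,0)$ tend to the indicator of a ball gives $\bar E(1)\ge0$.

Now let $\bar y$ have gradient $F^+$ in finitely many bounded intervals of $x_d$, and $F^-$ elsewhere. Its excess energy is zero. Let $u$ be piecewise smooth and $\psi$ smooth, both periodic in $x'$ and compactly supported in $x_d$, with $u+\psi\,\partial_d\bar y$ continuous. Define

$$y_\epsilon(x+\epsilon\psi e_d)=\bar y(x)+\epsilon(u+\psi\,\partial_d\bar y)(x).$$

The excess energy of $y_\epsilon$ is nonnegative for small $\epsilon$. So its second derivative at $\epsilon=0$ is nonnegative. By the computation (2.3), that derivative consists of the bulk terms of $Q$ and one interface term for each interface.

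Take $u=\operatorname{Re}(w(x_d)e^{i\xi\cdot x'})$. Testing near one interface, with the others far away, gives $Q_\xi\ge0$. For the slab $0<x_d<L$ of phase $+$ we obtain

$$Q^L(w):=\int_{-\infty}^0e^-(w)+\int_0^Le^+(w)+\int_L^\infty e^-(w)+I(w(0))-I(w(L))\ge0.\tag{6.1}$$

Here $w(0)$ and $w(L)$ are the pairs of traces, with the trace from phase $+$ listed first. Both lie in $S_{\mathbb C}$. By density, (6.1) holds for all such piecewise $H^1$ functions.

The same inequality holds with the phases exchanged: use two very wide slabs of phase $+$ at distance $L$. For a given $\xi$ we may therefore assume that the polynomial of phase $+$ has simple roots.

### Step 2: the interaction of two null modes

Suppose $Q_\xi(w)=0$. Since $Q_\xi\ge0$, we have $Q_\xi(w,\phi)=0$ for every admissible $\phi$. Write

$$\mathsf N(p):=N^+(\xi+pe_d)=\mathsf Tp^2+(\mathsf R+\mathsf R^T)p+N^+(\xi),$$

where $r\cdot\mathsf R\tilde r=D^2W(F^+)(r\otimes e_d,\tilde r\otimes\xi)$. The dot product is bilinear, without conjugation. By (H), $\det\mathsf N$ has no real roots. Since its roots are simple,

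$$w^+(x_d)=\sum_jr_je^{ip_jx_d},\qquad\mathsf N(p_j)r_j=0,\qquad\operatorname{Im}p_j>0,$$

with distinct $p_j$. Suppose $w^+\ne0$. Keep only the terms with $r_j\ne0$, and put $m=\min_j\operatorname{Im}p_j$.

Let $\mathsf t=\mathsf T(w^+)'+i\mathsf Rw^+$ be the traction. On $x_d>0$ we have $e^+(w,\phi)=(\mathsf t\cdot\bar\phi)'$. Consequently, for every $x_*>0$,

$$\text{the part of }Q_\xi(w,\phi)\text{ coming from }\{x_d<x_*\}\text{ equals }(\mathsf t\cdot\bar\phi)(x_*).\tag{6.2}$$

This part includes the interface term at $0$.

Define $w_L=w$ on $x_d<L$, and $w_L=w^+(L)e^{L-x_d}$ on $x_d>L$. It has no jump at $L$, so it is admissible in (6.1). By (6.2),

$$Q^L(w_L)=O(e^{-2mL}).$$

The reflection $\phi^\sharp(x_d)=\overline{\phi(L-x_d)}$ preserves $Q^L$. Indeed, it preserves the densities $e^\pm$, and $I(\bar\omega)=-I(\omega)$. The Cauchy–Schwarz inequality for the nonnegative form $Q^L$ gives

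$$|Q^L(w_L,w_L^\sharp)|\le Q^L(w_L)=O(e^{-2mL}).\tag{6.3}$$

We compute the left side exactly. By the reflection symmetry, the two half-lines $x_d<L/2$ and $x_d>L/2$ contribute equally. By (6.2),

$$Q^L(w_L,w_L^\sharp)=2(\mathsf t\cdot w^+)(L/2)=i\sum_{j,l}r_l\cdot\big(\mathsf T(p_j+p_l)+\mathsf R+\mathsf R^T\big)r_j\;e^{i(p_j+p_l)L/2}.$$

For $j\ne l$ the coefficient is $r_l\cdot(\mathsf N(p_j)-\mathsf N(p_l))r_j/(p_j-p_l)$. This vanishes because $\mathsf N$ is symmetric. Hence

$$Q^L(w_L,w_L^\sharp)=i\sum_j\big(r_j\cdot\mathsf N'(p_j)r_j\big)e^{ip_jL}.\tag{6.4}$$

At a simple root, the adjugate of $\mathsf N(p_j)$ is a nonzero multiple of $r_j\otimes r_j$. By Jacobi's formula, $r_j\cdot\mathsf N'(p_j)r_j$ is then a nonzero multiple of $(\det\mathsf N)'(p_j)$. So every coefficient in (6.4) is nonzero.

It follows that $e^{mL}Q^L(w_L,w_L^\sharp)$ equals a nonzero trigonometric sum in $L$, plus $o(1)$. It does not tend to zero as $L\to\infty$. This contradicts (6.3), and so $w^+=0$.

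### Step 3: the other phase

Now $w^-(0)\in\mathbb Ca$. Multiplying $w$ by a constant, we may take $w^-(0)$ real. Then $I(w(0))=0$, so $\int_{-\infty}^0e^-(w)=0$.

Extend $w^-$ to $x_d>0$ by $\overline{w^-(-x_d)}$. The result lies in $H^1(\mathbb R)$ and satisfies $\int_{\mathbb R}e^-=0$. By (H) and Plancherel's theorem it vanishes.

Thus $M(\xi)>0$ for every $\xi\neq0$, and Lemma 2.2 gives coercivity. ∎

**Condition (G) is generic.** For $d=2$ it holds whenever one of two discriminants is nonzero. For $d=3$ the two discriminants are binary forms in $\xi$, and (G) holds whenever their resultant is nonzero. These quantities are polynomials in the moduli, and they do not vanish identically. To see this, take $N^\pm(\xi+pe_d)=\operatorname{diag}(p^2+j\,q_\pm(\xi))_{j=1}^d$ with positive quadratic forms $q_\pm$, not proportional when $d=3$.

**Some nondegeneracy is necessary.** Let $d=2$ and $a=e_1$. Take $W\ge0$ equal near $F^\pm$ to $(H_{11}-H_{22})^2+(H_{12}+H_{21})^2$, where $H=F-F^\pm$. Then (H) holds and $W$ is quasiconvex at $F^\pm$. Identify $\mathbb R^2$ with $\mathbb C$. The fields $u^\pm=\pm e^{\pm i(x_1+ix_2)}$ decay away from the interface and have jump $2\cos x_1\in\mathbb Ra$. They are holomorphic, so they form a mode of zero energy.

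## 7. Proof of Theorem 5

**(a)** The hypothesis implies (H), $I=0$ and $e^\pm\ge0$. If $Q_\xi(w)=0$, then $w^\pm e^{i\xi\cdot x'}$ has zero symmetric gradient in the variable $F^\pm x$. It is therefore affine, and hence zero. So $M(\xi)>0$.

**(b)** Put $\mu_c=\mu-c^2$. Condition (H) says that $\mu_c>0$, $1+g_\pm>0$ and $1+g_\pm\varkappa_\pm^2>0$. The momentum jump condition gives $[h']=-\mu_c[J]/\theta$.

Normalize $\mu|\xi|^2=\mu_c$ and put $\tau=B^{-T}\xi$, so that $\varkappa_\pm=m_\pm|\tau|$. Components of $w$ orthogonal to $\tau$ and $e_d$ decouple and contribute a positive form. For the other two components put $X=i\,w\cdot\tau/|\tau|$ and $Y=w_d$. Then

$$e^\pm=\mu_c\big(|X'|^2+|X|^2+|Y'|^2+|Y|^2+g_\pm|\varkappa_\pm X+Y'|^2\big)+2h'(J^\pm)\sqrt\theta\,|\tau|\,(\operatorname{Re}X\bar Y)',$$

$$I=2\sqrt\theta\,|\tau|\,\frac{[Jh']}{[J]}\operatorname{Re}\big(X\overline{[Y]}\big).$$

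Here $X$ is continuous at $0$. Put $Y_\pm=\pm Y(0^\pm)$. Since $[Jh']/[J]-h'(J^\pm)=-\mu_cJ^\mp/\theta$, the exact derivatives and $I$ add up to

$$-2\mu_c\sum_\pm\varkappa_\mp\operatorname{Re}\big(X(0)\bar Y_\pm\big).$$

The lower half-line reduces to the upper one by the reflection $(x_d,Y)\mapsto(-x_d,-Y)$. Drop the subscript $\pm$. On $(0,\infty)$ the Euler–Lagrange system has the decaying solutions

$$(1,\varkappa)e^{-x_d},\qquad(\varkappa,p)e^{-px_d},\qquad p^2=\frac{1+g\varkappa^2}{1+g}.$$

Their conormal data $-(X',\,Y'+g(\varkappa X+Y'))(0)$ are $(1,\varkappa)$ and $(p\varkappa,1)$.

One checks that $\hat g(\varkappa^2-p)=p-1$. So the Dirichlet-to-Neumann matrix is $\mathrm{Id}+\hat g\,(\varkappa,-1)\otimes(\varkappa,-1)$. When $\varkappa=1$ the two solutions coincide, and the formula follows by continuity. Therefore $M/\mu_c$ is the form

$$\sum_\pm\Big((1-\varkappa_\mp^2)|X|^2+|Y_\pm-\varkappa_\mp X|^2+\hat g_\pm|Y_\pm-\varkappa_\pm X|^2\Big).$$

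Since $\hat g_\pm>-1$, we can minimize over $Y_\pm$. The minimum is $\mathcal D(\xi)|X|^2$, which proves the criterion.

On the jump set, $e_d$ is a common eigenvector of $\operatorname{Cof}((F^\pm)^TF^\pm)$, and $a$ is parallel to $(\operatorname{Cof}F^\pm)e_d$ [GT2]. So after a rotation $F^\pm$ have the stated block form.

Let $\theta'_\pm$ be the largest eigenvalue of $\operatorname{Cof}((F^\pm)^TF^\pm)$ on $e_d^\perp$. The conditions of [GT2], recalled in [FMPV, Appendix B], give

$$\theta'_\pm\le\theta,\qquad\frac\theta{\theta'_\pm}\ge\frac{(g_\pm+J^\mp/J^\pm)^2}{1+g_\pm}-g_\pm .$$

Since $\varkappa_\pm^2\le\theta'_\pm/\theta$, they imply

$$\varkappa_\pm\le1,\qquad1-\varkappa_\mp^2+\frac{g_\pm}{1+g_\pm}(\varkappa_+-\varkappa_-)^2\ge0 .$$

Note that $\varkappa_+\ne\varkappa_-$. If $g_\pm<0$, then $\hat g_\pm>g_\pm$, so the corresponding summand of $\mathcal D$ is positive. If $g_\pm\ge0$, the summand is at least $1-\varkappa_\mp^2\ge0$. Since $\min(\varkappa_+,\varkappa_-)<1$, at least one summand is positive. Hence $\mathcal D>0$. ∎

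For the family studied in [FMPV], $g_\pm=0$ and $\varkappa_\pm=2(J_0\pm1/\sqrt3)/(3\mu J_0)$. Then

$$\mathcal D=2\Big(1-\frac4{9\mu^2}-\frac4{27J_0^2\mu^2}\Big),$$

which is twice their parameter $\delta_1$. Their threshold $\mu_*$ therefore separates nonlinear stability from nonlinear ill-posedness, under both the Maxwell rule and dissipative kinetics.
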